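\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\sO}{\mathsf O}
\newcommand{\sK}{\mathsf K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sB}{\mathsf B}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sP}{\mathsf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\si}{\mathfrak C^{\frac\infty2}}
\newcommand{\bt}{\boxtimes}
\newcommand{\ot}{\otimes}
\newcommand{\md}{\textup{-mod}}
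\newcommand{\UL}{U_q^{\mathrm{Lus}}}
\newcommand{\UK}{U_q^{\mathrm{KD}}}
\newcommand{\Co}{\mathrm C^\bullet}
\newcommand{\KL}{\mathrm{KL}_G}
\newcommand{\Mxd}{\mathrm{Rep}^{\mathrm{mxd}}_q(G)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title[Semi-infinite cohomology at all rational levels]{Semi-infinite cohomology and the extended Kazhdan--Lusztig equivalence at all non-critical rational levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kazhdan--Lusztig braided equivalence for every simple Lie algebra and every negative rational level. We then extend it to an equivalence between Iwahori-equivariant affine Lie algebra modules and modules over the mixed quantum group. The extension turns semi-infinite cohomology into cohomology of the Kac--De Concini algebra at negative level, and of Lusztig's algebra at positive level. This extends a theorem of C.-C.~Liu to all Iwahori-equivariant modules and all positive rational levels. It also proves the two formulas left as conjectures in that work, one of them after a cohomological shift is corrected.
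\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic setup}
Let $G$ be a simple, simply connected complex group, with Lie algebra $\g=\n^-\oplus\ft\oplus\n$, and put $d=\dim\n$. We write $\Lambda\supset\Lambda^+$ for the weights and the dominant weights, $\le$ for the dominance order, and $p$ for Kostant's partition function. The symbols $W,w_0,\rho,h^\vee$ have their usual meaning, and long roots have square length $2$. Put $\cO=\C[[t]]$ and $\K=\C((t))$, and let $I\subset G(\cO)$ be the Iwahori subgroup.

Fix \emph{any} rational number $k<0$. It determines a negative level, a positive level and a quantum parameter:
\[
\kappa'=k-h^\vee,\qquad \kappa=-k-h^\vee,\qquad q^y=\exp(\pi\sqrt{-1}\,y/k).
\]
We write $\si(\n(\K),M)^\mu$ for the multiplicity of the Fock module of weight $\mu$ in the semi-infinite complex formed with respect to $\n(\cO)$, and likewise for $\n^-$. The algebras $\UL(\n^\pm)$ are the divided power forms, and the Kac--De Concini algebra $\UK(\n^\pm)$ is the graded dual of $\UL(\n^\mp)$. Gaitsgory's DG category $\Mxd$ consists of modules over the mixed quantum group, whose halves are $\UL(\n)$ and $\UK(\n^-)$; see Section~\ref{ss:quantum}.

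\subsection{The main results}
Liu \cite[Theorem 5.4]{Liu} proved that
\begin{equation}\label{eq:liu}
\si(\n(\K),M)^\mu\cong\Co(\UL(\n),\KL^\kappa(M))^\mu,\qquad M\in\hat\g_\kappa\md^{G(\cO)}.
\end{equation}
The functor $\KL^\kappa$ is obtained by duality from the Kazhdan--Lusztig equivalence at level $\kappa'$. So \eqref{eq:liu} presupposes that equivalence, whose known proofs exclude some levels. We first remove this restriction.

\begin{Theorem}\label{A}
For every $\g$ and every $k\in\mathbb Q_{<0}$, the category of $G(\cO)$-integrable $\hat\g_{\kappa'}$-modules of finite length is braided equivalent to the category of finite-dimensional weight modules over $\UL(\g)$. The equivalence takes each Weyl module to the quantum Weyl module of the same highest weight.
\end{Theorem}

From now on $\KL$ denotes any equivalence as in Theorem~\ref{A}. In particular, it may be the original one of \cite{KL} at the levels treated there.

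\begin{Theorem}\label{B}
There is an equivalence of DG categories $F:\hat\g_{\kappa'}\md^I\to\Mxd$ with the following properties.
\begin{enumerate}
\item It extends $\KL$, that is, $F\circ\mathrm{obliv}\cong\mathrm{obliv}\circ\KL$.
\item It takes the Wakimoto module $\W_\xi$ to the Verma module $\MM_\xi$, for all $\xi\in\Lambda$.
\item It takes fusion with a $G(\cO)$-integrable module $V$ to tensoring with $\KL(V)$.
\end{enumerate}
\end{Theorem}

By duality, $F$ gives an equivalence $F^\kappa:\hat\g_\kappa\md^I\to\Mxd$ extending $\KL^\kappa$. Recall also Liu's $!$-generalized functor
\[
\si_!(\n(\K),M)^\mu=\colim_{\check\lambda}\si(\n(\K),\,j_{\check\lambda,*}\star_Ij_{-\check\lambda,*}\star_IM)^\mu .
\]
Here $\check\lambda$ runs over dominant coweights, and $j_{w,*}$ is the costandard D-module on the affine flag variety. The transition maps insert the nonzero morphism $\delta\to j_{\check\nu,*}\star j_{-\check\nu,*}$, which is unique up to a scalar.

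\begin{Theorem}\label{C}
The following isomorphisms hold for all $\mu\in\Lambda$, functorially in $M$.
\begin{enumerate}
\item For $M\in\hat\g_\kappa\md^I$,
\[\si(\n(\K),M)^\mu\cong\Co(\UL(\n),F^\kappa(M))^\mu.\]
\item For $M\in\hat\g_{\kappa'}\md^I$,
\[\si(\n^-(\K),M)^\mu\cong\Co(\UK(\n^-),F(M))^\mu.\]
\item For $M\in\hat\g_{\kappa'}\md^{G(\cO)}$,
\[\si(\n(\K),M)^\mu\cong\Co(\UK(\n),\KL(M))^\mu.\]
\item For $M\in\hat\g_\kappa\md^{G(\cO)}$,
\[\si_!(\n(\K),M)^\mu\cong\Co(\UK(\n),\KL^\kappa(M))^\mu[2d].\]
\end{enumerate}
\end{Theorem}

Part (1) contains \eqref{eq:liu}. Part (3) is the negative level conjecture of Gaitsgory recorded in \cite[(3)]{Liu}. Part (4) is \cite[Conjecture 5.6]{Liu}, with the shift $[2d]$ that the above normalization of $\si_!$ requires. We do not address the factorization conjecture \cite[Conjecture 1.1]{Liu}, or the compatibility with the Arkhipov--Bezrukavnikov action proposed in \cite[\S11]{Ga}.

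\subsection{Earlier work}
Kazhdan and Lusztig \cite{KL} proved Theorem~\ref{A} for simply laced $\g$, excluding some small numerators of $k$ outside type $A$. The restriction comes from their proof of rigidity; for recent rigidity criteria see \cite{EP,Mc}. For the other types, Lusztig \cite{Lu2} stated the equivalence above an unspecified bound. J.~Liu and Wang \cite{LW} still use it as a hypothesis in those types, and announce a proof for the levels opposite to admissible ones.

Theorem~\ref{B} was conjectured by Gaitsgory \cite{Ga}. He also showed that his conjecture implies Theorem~\ref{C}(2), and studied its dual at positive level. Chen and Fu \cite{CF} constructed an equivalence between the two categories of Theorem~\ref{B} by factorization methods, under lower bounds on the order of $q$. Their construction is independent of the Kazhdan--Lusztig functor. We know of no comparison of the two, and parts (3) and (4) of Theorem~\ref{C} depend on one. For $q$ of odd order, Losev \cite{Lo} described the blocks of $\Mxd$ in terms of the affine Hecke category; see also Situ \cite{Si}.

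\subsection{Idea of the proofs}
For Theorem~\ref{A} we deform the level and start from Drinfeld's equivalence on the generic fibre. Multiplicities in fusion products with a large Weyl module define a lattice in each quantum group module. Analytic continuation in the highest weight shows that this lattice does not depend on the Weyl module. It is then multiplicative and stable under divided powers. A Steinberg module and Jantzen's sum formula finish the proof. Rigidity is a consequence, and is not used.

For Theorem~\ref{B}, the weight spaces of $F(N)$ are spaces of maps from fusion products of Verma and Weyl modules, in imitation of \cite{KL}. The negative half of the quantum group acts through the double braiding, as in the quantum moment maps of \cite{BBJ}. To see that $F$ is an equivalence, we deform the highest weights and compare the determinants of Kac--Kazhdan and De Concini--Kac. Deformation is also the main tool of \cite{Lo}, and we take the use of Euler characteristics of torsion $\Ext$ groups from \cite{AK}.

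\subsection{Structure}
Sections~\ref{s:alg} and~\ref{s:geo} are preparatory. Theorem~\ref{A} is proved in Section~\ref{s:KL}. Section~\ref{s:wak} treats Wakimoto modules and their fusion products. Theorems~\ref{B} and~\ref{C} are proved in Sections~\ref{s:ext} and~\ref{s:coh}.

\section{Preparation: highest weight categories}\label{s:alg}

\subsection{Affine Lie algebras}
Let $\sO$ be the abelian category of $I$-integrable $\hat\g_{\kappa'}$-modules of finite length, and $\sK$ its subcategory of $G(\cO)$-integrable modules. The DG categories $\hat\g_{\kappa'}\md^I$ and $\hat\g_{\kappa'}\md^{G(\cO)}$ are the ind-completions of $D^b(\sO)$ and $D^b(\sK)$. Allowing arbitrary real $\ft$-weights gives a category $\tilde\sO$, of which $\sO$ is a direct summand.

These are highest weight categories. Each is a union of \emph{truncations} having finitely many simple objects. The standard objects are the Verma modules $\M_\lambda$, respectively the Weyl modules $\V_\lambda$ induced from the simple $\g$-modules $V_\lambda$. The costandard objects are their contragredient duals. A \emph{flag} is a finite filtration by standard objects, and a \emph{coflag} is one by costandard objects.

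We grade modules by the generalized eigenvalues of the Sugawara operator $L_0$. The affine highest weight $\hat\lambda$ of $\M_\lambda$ then has $L_0$-degree $(\lambda,\lambda+2\rho)/2k$. Since $k<0$, the theorem of Kac and Kazhdan \cite{KK} shows that $\Ext^\bullet(\M_\mu,\M_\lambda)\ne0$ forces $\mu+\rho$ into the convex hull of $W(\lambda+\rho)$. Hence
\begin{equation}\label{eq:order}
\Ext^\bullet(\M_\mu,\M_\lambda)\ne0\ \Longrightarrow\ |\mu+\rho|\le|\lambda+\rho|,\ \text{ and }\ \mu\le\lambda\text{ if $\lambda$ is dominant}.
\end{equation}
The highest weights of the composition factors of $\M_\lambda$ obey the same bounds. Thus $\sK$ is a highest weight category for the dominance order. For $N\in\sK$ and $\mu\in\Lambda^+$ we have
\begin{equation}\label{eq:ext}
\Ext_\sK^\bullet(\V_\mu,N)=H^\bullet(\hat\n,N)_{\hat\mu}=\Ext^\bullet_\sO(\M_\mu,N).
\end{equation}

Put $S=\C[[h]]$. We use two different deformations. In $\sK_S$ the level is $\kappa'+h$. In $\sO_S$ the level is unchanged, but $\ft$ acts on the component $N_\mu$ by $\mu+h\rho$. Their truncations are split highest weight categories over $S$ in the sense of \cite{Ro}, and become semisimple when $h$ is inverted; see \cite{Fi}. The objects killed by $h$ form $\sK$ and $\sO$. Deformed standard objects keep their names.

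\subsection{Quantum groups}\label{ss:quantum}
Let $\sC$ be the category of finite-dimensional weight modules over $\UL(\g)$ \cite{Lu1}. Here $K_i$ acts in weight $\mu$ by $q^{(\alpha_i,\mu)}$, and $E_i$ has coproduct $E_i\ot1+K_i\ot E_i$. It is a highest weight category with Weyl modules $\VV_\lambda$. Replacing $k$ by $k+h$ gives its deformation $\sC_S$.

Put $U^+=\UL(\n)$ and $U^-=\UK(\n^-)$, and let $\sB$ be the category of finite-dimensional graded $U^+$-modules. The braiding $c_{V,Y}:V\ot Y\to Y\ot V$ is defined and natural for $V\in\sC$ and $Y$ any union of objects of $\sB$. If $v$ has weight $\mu$ and $y$ is a highest weight vector of weight $\lambda$, then
\begin{equation}\label{eq:R}
c_{V,Y}(v\ot y)=q^{(\mu,\lambda)}y\ot v.
\end{equation}

Let $\sQ_S$ be the category of graded, locally nilpotent $S\ot U^+$-modules $Y$ with natural isomorphisms $\sigma_X:Y\ot X\to X\ot Y$, for $X\in\sB$, such that
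\[
\sigma_{X\ot X'}=(1\ot\sigma_{X'})(\sigma_X\ot1),\qquad \sigma_{\C_\lambda}(y\ot1)=q^{(\mu+2h\rho,\lambda)}\,1\ot y\quad(y\in Y_\mu).
\]
Its specialization $\sQ$ at $h=0$ is the relative Drinfeld center that defines modules over the mixed quantum group \cite[\S\S4--5]{Ga}. The deformation shifts weights by $h\rho$ and leaves $q$ unchanged.

The datum $\sigma$ amounts to a compatible action of $U^-$. Restriction to $U^+$ has the exact left adjoint $\Ind X=U^-\ot X$, and restriction to $U^-$ has an exact right adjoint $\mathrm{coInd}$. On $\sQ$ both satisfy the projection formula. The Verma modules are $\MM_\xi=\Ind\C_\xi$. They generate a subcategory $\sQ^c\subset D^b(\sQ)$, whose ind-completion is $\Mxd$. Cohomology functors are extended from compact objects by continuity.

The dual PBW basis gives $U^-$ a filtration whose associated graded algebra is a quantum polynomial ring, with one generator for each negative root \cite{DK}. By the Koszul resolution, the trivial $U^-$-module is perfect, and
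\begin{equation}\label{eq:gor}
\Co(U^-,\MM_\xi)=\C_{\xi+2\rho}[-d].
\end{equation}
The same statement for $\UK(\n)$ gives Poincar\'e duality for $V\in D^b(\sC)$:
\begin{equation}\label{eq:PD}
\bigl(\Co(\UK(\n),V)^{-\mu-2\rho}\bigr)^*\cong\Co(\UK(\n),V^*)^\mu[d].
\end{equation}

\subsection{Determinants}
When the groups $\Ext^i(X,Y)$ are torsion $S$-modules, put $\chi(X,Y)=\sum(-1)^i\operatorname{length}\Ext^i(X,Y)$. Let $n(\mu,\xi)=1$ if $\hat\xi-\hat\mu$ is a positive integer multiple of a positive real root, and $n(\mu,\xi)=0$ otherwise. If $\xi-\mu=m\alpha$ for a root $\alpha$, then
\begin{equation}\label{eq:y}
\hat\xi-\hat\mu=m\Bigl(\alpha-\frac yk\delta\Bigr),\qquad y=(\xi+\rho,\alpha)-\frac m2(\alpha,\alpha).
\end{equation}

\begin{Lemma}\label{l:det}
In $\sO_S$ we have $\chi(\M_\mu,\M_\xi)=-n(\mu,\xi)$ for $\mu\ne\xi$. In $\sK_S$ and $\sC_S$ we have $\chi(\V_\mu,\V_\lambda)=\chi(\VV_\mu,\VV_\lambda)$ for $\mu\ne\lambda$.
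\end{Lemma}

\begin{proof}
Fix $\beta=\hat\xi-\hat\mu$, and let the affine highest weight vary in the finite complex $\Co(\hat\n,\M_\xi)_{\hat\xi-\beta}$. The corresponding complex for $\M_\xi^\vee$ is acyclic. So the determinant of the first complex is an alternating product of Shapovalov determinants. By \cite{KK}, it is a constant times $\bigl(2(\hat\xi+\hat\rho,\beta)-(\beta,\beta)\bigr)^{-n(\mu,\xi)}$. Restricting to the direction $h\rho$ proves the first claim.

The same Euler characteristic is obtained in the direction of the level, provided $\beta$ has nonzero $\delta$-coefficient. The Casimir operator then makes the complex generically acyclic. This covers every nonzero term obtained by inserting the BGG resolution of $\V_\lambda$ in \eqref{eq:ext}. Write $\ch(\mu)$ for Weyl's character expression, $a_\alpha=\langle\lambda+\rho,\check\alpha\rangle$, and $q_\alpha=q^{(\alpha,\alpha)/2}$. Using \eqref{eq:y} and the symmetry $\ch(\lambda-m\alpha)=-\ch(\lambda-(a_\alpha-m)\alpha)$, we get
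\begin{equation}\label{eq:jantzen}
\sum_{\mu\ne\lambda}\chi(\V_\mu,\V_\lambda)\ch(\mu)=\sum_{\alpha>0}\ \sum_{0<m<a_\alpha,\ q_\alpha^{2m}=1}\ch(\lambda-m\alpha).
\end{equation}
The quantum sum formula \cite[\S7]{AK} says that the corresponding expression for $\sC_S$ is
\[
-\ch(\VV_\lambda^\vee/\VV_\lambda)=\sum_{\alpha>0}\ \sum_{0<m<a_\alpha}\operatorname{val}_h([m]_{q_\alpha})\ch(\lambda-m\alpha).
\]
If $q_\alpha^2\ne1$, the contributions of $\alpha$ agree term by term. If $q_\alpha^2=1$, both vanish, the first by the symmetry above.
\end{proof}

Call a weight $\zeta$ \emph{special} if $(\zeta+\rho,\alpha)\in k\Z$ for all roots $\alpha$. There are special weights arbitrarily deep in $\Lambda^+$.

\begin{Corollary}\label{c:special}
If $\zeta\in\Lambda^+$ is special, then $\V_\zeta$ and $\VV_\zeta$ are simple modulo $h$, and each is the only standard object in its block. In particular, both are projective.
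\end{Corollary}

\begin{proof}
For special $\lambda$, the sum \eqref{eq:jantzen} vanishes by the symmetry $m\leftrightarrow a_\alpha-m$. For other $\lambda$, none of the weights $\lambda-m\alpha$ in it is special. By induction on $\lambda$, no composition factor of such a Weyl module has special highest weight.
\end{proof}

\begin{Lemma}\label{l:shap}
In $\sQ_S$, the determinant of the pairing $U^+_{\xi-\mu}\times(\MM_\xi)_\mu\to(\MM_\xi)_\xi=S$ has valuation $\sum_{\eta<\xi}\bigl(n(\eta,\xi)+n(\xi,\eta)\bigr)p(\eta-\mu)$.
\end{Lemma}

\begin{proof}
By \cite[\S1.9]{DK}, the determinant is a monomial times
\[
C(q)\prod_{\alpha>0,\ m\ge1}\bigl(1-q^{2(\xi+h\rho+\rho,\alpha)-m(\alpha,\alpha)}\bigr)^{p(\xi-\mu-m\alpha)}.
\]
The factor $C(q)$ is an extreme coefficient in the highest weight variables. It is the determinant of the Hopf pairing between $U^+$ and $U^-$, hence a unit. Now use \eqref{eq:y}.
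\end{proof}

\section{Preparation: conformal blocks}\label{s:geo}

The fusion product is due to Kazhdan and Lusztig. Its action on category $\cO$ was studied in \cite{Ya}, and in type $A$ in \cite{VV}. We give the construction in the generality that we need.

Fix $A=S/h^n$. We treat two cases at once:
\begin{itemize}
\item[(a)] $X,Y,V_i\in\sK_A$, and $\fl=\g$;
\item[(b)] $X,Y\in\sO_A$ (or $X,Y\in\tilde\sO$ and $A=\C$), $V_i\in\sK$, and $\fl=\ft$.
\end{itemize}
Tensor products and duals are taken over $A$, after extending the scalars of $V_i$ in case (b). Place $X$ at $0\in\mathbb P^1$, the modules $V_i$ at distinct points $z_i\in\C^\times$, and the graded dual $Y'$ at $\infty$. Let $\g_{\rm out}$ be the Lie algebra of $\g$-valued functions regular away from these points. A \emph{block} is a $\g_{\rm out}$-invariant functional on $X\ot V_1\ot\dots\ot V_r\ot Y'$. We write $\HH(X,V_1,\dots,V_r;Y)$ for the module of blocks.

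\begin{Lemma}\label{l:blocks}
Suppose that $X$ and the $V_i$ have flags, and that $Y$ has a coflag. Then $H_{>0}(\g_{\rm out},\fl;X\ot\bigotimes V_i\ot Y')=0$. On such modules $\HH$ is $A$-free and exact in each argument. For standard $X,V_i$ and costandard $Y$, of highest weights $\lambda,\lambda_i,\xi$, evaluation identifies $\HH$ with
\[
\textup{(a)}\ \ A\ot\Hom_\g\Bigl(V_\lambda\ot\bigotimes V_{\lambda_i},V_\xi\Bigr),\qquad\textup{(b)}\ \ A\ot\Bigl(\bigl(\bigotimes V_{\lambda_i}\bigr)_{\xi-\lambda}\Bigr)^*.
\]
\end{Lemma}

\begin{proof}
In the last situation, the tensor product is induced from a product of parahoric subalgebras. This product and $\g_{\rm out}$ together span the product of the loop algebras, and they intersect in $\fl$. So, as a $\g_{\rm out}$-module, the tensor product is induced from $\fl$. Shapiro's lemma gives the claims in this case, and the general case follows by d\'evissage.
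\end{proof}

\begin{Proposition}\label{p:fusion}
The functor $\HH(X,V;-)$, with $V$ placed at $1$, is represented by an object $X\bt V$.
\begin{enumerate}
\item The product $\bt$ is right exact. It is exact on modules with flags, and preserves them. The multiplicities are given by Lemma~\ref{l:blocks}.
\item The category $\sK_A$ is braided monoidal. The categories $\sO_A$ and $\tilde\sO$ are right module categories over $\sK$, compatibly with $\sK\subset\sO$.
\item Put $\theta=\exp(2\pi\sqrt{-1}L_0)$ and $e_{X,V}=\theta_{X\bt V}(\theta_X\bt\theta_V)^{-1}$. In case \textup{(a)}, $e_{X,V}$ is the double braiding. In both cases, omitting identity factors,
\begin{equation}\label{eq:braid}
e_{X\bt V,V'}=c_{V',V}\,e_{X,V'}\,c_{V,V'}.
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $X$ and $V$ have flags. On each truncation, $\HH(X,V;-)$ is left exact with finite-dimensional values, so it is represented by some $Z$. It is exact on modules with coflags, and each costandard module embeds in an injective one with such a cokernel. Hence $\Ext^1(Z,-)$ vanishes on costandard modules. Since the corresponding $\Hom$ modules are $A$-free, $Z$ has a flag with the stated multiplicities. Only finitely many of these are nonzero, so $Z$ stabilizes as the truncation grows. Exactness on modules with flags is tested against injectives, using Lemma~\ref{l:blocks}. General $X$ and $V$ are handled by presentations. This proves (1).

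The universal block gives an intertwining operator $\Y(v,z):X\to(X\bt V)\{z\}[\log z]$. Its coefficients span a submodule, which by universality is all of $X\bt V$.

For modules as in Lemma~\ref{l:blocks}, the blocks form a vector bundle over the space of points $z_i$. The operators $L_{-1}$ give it a flat connection. This connection is an iterated extension of Knizhnik--Zamolodchikov (KZ) connections, so it has regular singularities. Morphisms $f:(X\bt V_1)\bt V_2\to Y$ and $g:X\bt(V_1\bt V_2)\to Y$ give formal horizontal sections
\[
f\,\Y(v_2,z_2)\Y(v_1,z_1)x\qquad\text{and}\qquad g\,\Y(\Y(v_2,z_2-z_1)v_1,z_1)x.
\]
They converge by regularity, and extend to the region $0<z_1<z_2$. They determine $f$ and $g$, by the spanning property. Both $\Hom$ modules, and the module of horizontal sections, are $A$-free of the same rank by (1). So all three are isomorphic. Taking $Y$ injective gives the associator.

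With three modules $V_i$, each bracketing gives a convergent expansion at one corner of the pentagon $0<z_1<z_2<z_3$ in $\overline{M}_{0,5}$. The associators are the parallel transports along its sides. The pentagon is simply connected, so the pentagon identity holds. The unit is $\V_0$. The braiding is the half turn exchanging two points, and $e_{X,V}$ is the monodromy of $\Y(v,z)$ around $0$. The hexagon identities and (3) are then relations between braids.
\end{proof}

These constructions are compatible with reduction modulo powers of $h$. They therefore pass to $\sK_S$ and $\sO_S$ by inverse limit.

Let $\nu$ be real and dominant, and let $\lambda\in\Lambda^+$. Then $|\nu+\mu+\rho|<|\nu+\lambda+\rho|$ for each weight $\mu\ne\lambda$ of $V_\lambda$. By \eqref{eq:order}, the flag of $\M_\nu\bt\V_\lambda$ begins with an embedding
\begin{equation}\label{eq:phi}
\phi_{\nu,\lambda}:\M_{\nu+\lambda}\to\M_\nu\bt\V_\lambda,
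\end{equation}
and every morphism between these modules is a multiple of it. The same holds with several Weyl factors. The composite $\M_\lambda\to\M_0\bt\V_\lambda\to\V_\lambda$ in $\sO$ is surjective, because the cokernel of $\phi_{0,\lambda}$ has no composition factor of highest weight $\lambda$.

\section{The Kazhdan--Lusztig equivalence at every negative level}\label{s:KL}

In this section we write $XV$ for $X\bt V$. Objects of $\sK_S$ are assumed to have flags.

\subsection{Lattices in the generic fibre}
Over $\C((h))$ the category $\sK_S$ is semisimple. Its three-point blocks are $\g$-maps, and its associator is the KZ connection matrix. So it is Drinfeld's category at $\hbar=1/(k+h)$. That category is defined over the field of meromorphic functions of $\hbar\in\C$. Over the extension $\C((\hbar))$ of this field, it is braided equivalent to the category of quantum group modules with $q=\exp(\pi\sqrt{-1}\hbar)$ \cite{Dr}. Choose a common extension $L$ of $\C((h))$ and $\C((\hbar))$ over the field of meromorphic functions. We obtain an exact braided functor $V\mapsto V_L$ to quantum group modules over $L$. It preserves highest weights, and becomes an equivalence when scalars are extended to $L$.

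An object $Z$ has a canonical subquotient for each interval in $\Lambda^+$. Its layer at $\zeta$ is $\V_\zeta\ot m_\zeta(Z)$, where $m_\zeta(Z)=\Hom(Z,\V_\zeta^\vee)^*$ is exact in $Z$. Refine $\le$ to a total order $\preceq$ on $\Lambda$ by a generic linear functional that is positive on positive roots. Let $Z^{\preceq\zeta}$ be the quotient of $Z$ formed by the layers $\preceq\zeta$.

Choose highest weight vectors $v_\lambda\in(\V_\lambda)_L$ so that the top layer $\V_{\lambda+\mu}\subset\V_\lambda\V_\mu$ identifies $Sv_{\lambda+\mu}$ with $S(v_\lambda\ot v_\mu)$. To do so, choose them for the fundamental weights $\omega_i$ and take tensor products. By \eqref{eq:R}, the order of the factors is immaterial.

A vector $u\in(Z_L)_\zeta$ has image $v_\zeta\ot[u]$ in $Z_L^{\preceq\zeta}$, with $[u]\in m_\zeta(Z)\ot L$. This identifies $m_\zeta(Z)\ot L$ with the $\zeta$-weight space of $Z_L/\sum F_iZ_L$. For sufficiently dominant $\lambda$, the map $u\mapsto[v_\lambda\ot u]$ is an isomorphism $(V_L)_\eta\to m_{\lambda+\eta}(\V_\lambda V)\ot L$. Define a graded $S$-lattice in $V_L$, exact in $V$, by
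\[
\Phi^\lambda(V)_\eta=\{u\in(V_L)_\eta:[v_\lambda\ot u]\in m_{\lambda+\eta}(\V_\lambda V)\}.
\]

\begin{Lemma}\label{l:key}
The lattice $\Phi^\lambda(V)$ is independent of the sufficiently dominant weight $\lambda$.
\end{Lemma}

\begin{proof}
Put $\zeta=\lambda+\eta$ and $Z=(\V_\lambda V)^{\preceq\zeta}$. For $\lambda'\in\Lambda^+$, put $\xi=\lambda'+\zeta$ and consider
\[
j:\V_{\lambda'+\lambda}V\to\V_{\lambda'}\V_\lambda V\to\V_{\lambda'}Z.
\]
We have $m_\xi(\V_{\lambda'}Z)=m_\zeta(Z)$, and $m_\xi(j)$ sends $[v_{\lambda'+\lambda}\ot u]$ to $[v_\lambda\ot u]$. Hence $\Phi^{\lambda'+\lambda}(V)\subset\Phi^\lambda(V)$, and we must show that $m_\xi(j)$ is surjective. By exactness we may take $V=\V_\mu$. By Nakayama's lemma we may set $h=0$.

We replace $\lambda'$ by a continuous parameter. Put $m_\tau(X)=\Hom(X,\M_\tau^\vee)^*$ for $X\in\tilde\sO$; on $\sK$ this agrees with the previous notation. For $\nu=x\rho$ with $x\ge0$, let
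\[
j_\nu:\M_{\nu+\lambda}V\to\M_\nu\V_\lambda V\to\M_\nu Z.
\]
We claim that $m_{\nu+\zeta}(j_\nu)$ is surjective for all $x$ outside a discrete set.

By Lemma~\ref{l:blocks}, a morphism $g:\M_\nu Z\to\M_{\nu+\zeta}^\vee$ is determined by its value $g_0\in m_\zeta(Z)^*$ on highest weight vectors, and $g_0$ is arbitrary. That lemma holds equally over $\C[x]$. So for fixed $g_0$, the matrix coefficients of the block $g$ are polynomials in $x$. Form the associated four-point block, with $\V_\lambda$ at $z$ and $V$ at $1$, and evaluate it on the highest weight vectors at $0$ and $\infty$. We get a solution $\psi(x,z)\in((V_\lambda\ot V_\mu)_\zeta)^*$ of the trigonometric KZ equation, whose coefficients are affine in $x$.

The residue of this equation at $z=1$ does not depend on $x$, and the expansion of $\psi$ there has coefficients polynomial in $x$. The expansion therefore converges locally uniformly in $x$, and $\psi$ is entire in $x$ for $0<z<1$. The residue at $z=0$ is block triangular. Its diagonal blocks are the scalars
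\[
\frac{(\nu,\lambda)}k+\frac{|\nu+\mu'+\rho|^2-|\nu+\lambda+\rho|^2}{2k},
\]
indexed by weights $\mu'$ of $V_\lambda$. Since $k<0$, the block $\mu'=\lambda$ has strictly the smallest real part for $x$ in a complex neighbourhood of $[0,\infty)$. Hence $\lim_{z\to0}z^{-(\nu,\lambda)/k}\psi(x,z)$ exists and is holomorphic there. Let $\psi_0(x)\in((V_\mu)_\eta)^*$ be its value on the highest weight vector of $V_\lambda$.

For $x\ge0$, the lowest $L_0$-eigenspace of $\M_\nu\V_\lambda$ lies in $\M_{\nu+\lambda}$. Expanding the four-point block as a product thus shows that $\psi_0(x)$ is, up to a nonzero scalar, the functional attached to $g\circ j_\nu$ by Lemma~\ref{l:blocks}. So $m_{\nu+\zeta}(j_\nu)$ is surjective exactly when the linear map $g_0\mapsto\psi_0(x)$ is injective. This holds at $x=0$: every $g$ then factors through $\V_0Z=Z$, and $\M_\lambda V\to Z$ is surjective. The claim follows by analyticity.

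Choose $\nu$ as in the claim, with $\nu'=\nu-\lambda'$ dominant. By the uniqueness in \eqref{eq:phi}, the square
\[
\begin{array}{ccc}
\M_{\nu+\lambda}V&\xrightarrow{\ j_\nu\ }&\M_\nu Z\\
\downarrow&&\downarrow\\
\M_{\nu'}\V_{\lambda'+\lambda}V&\xrightarrow{\ 1\bt j\ }&\M_{\nu'}\V_{\lambda'}Z
\end{array}
\]
commutes up to a nonzero scalar. Apply $m_{\nu+\zeta}$. The right arrow is an embedding whose cokernel has a flag, so it stays injective, and is bijective by dimension. Hence the bottom arrow becomes surjective. Now $j$ factors through $Y^{\preceq\xi}$, where $Y=\V_{\lambda'+\lambda}V$. Also $m_{\nu'+\xi}(\M_{\nu'}Y^{\preceq\xi})=m_\xi(Y)$, naturally in $Y$. Therefore $m_\xi(j)$ is surjective.
\end{proof}

We write $\Phi(V)$ for this lattice. The choice of the vectors $v_\lambda$ gives $\Phi(\V_\zeta)_\zeta=Sv_\zeta$. Together with exactness and the maps $\V_{\lambda'+\lambda}\to\V_{\lambda'}\V_\lambda$, this yields
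\begin{equation}\label{eq:Phi}
[\Phi(Z)_\zeta]=m_\zeta(Z),\qquad v_\lambda\ot\Phi(V)\subset\Phi(\V_\lambda V).
\end{equation}

\subsection{Tensor products and divided powers}

\begin{Lemma}\label{l:mon}
We have $\Phi(VV')=\Phi(V)\ot\Phi(V')$.
\end{Lemma}

\begin{proof}
Let $w=\sum u_a\ot u'_a\in\Phi(VV')_{\eta+\eta'}$, with $u_a$ of weight $\eta_a$. Take $\lambda,\lambda'$ sufficiently dominant, and put $Z=\V_\lambda V$ and $Z'=\V_{\lambda'}V'$. By \eqref{eq:Phi} and \eqref{eq:R},
\[
\sum q^{-(\lambda',\eta_a)}\,v_\lambda\ot u_a\ot v_{\lambda'}\ot u'_a\in\Phi(ZZ').
\]
Project to $Z^{\preceq\lambda+\eta}(Z')^{\preceq\lambda'+\eta'}$. The top layer of this product has multiplicity module $m_{\lambda+\eta}(Z)\ot m_{\lambda'+\eta'}(Z')$, and only the terms with $\eta_a=\eta$ survive. So the $(\eta,\eta')$-component of $w$ lies in $\Phi(V)\ot\Phi(V')$. This proves that $\Phi(VV')\subset\Phi(V)\ot\Phi(V')$.

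Filter $V_L\ot V'_L$ by the weight of the first factor, and $ZV'$ by the layers of $Z$. The isomorphism $w\mapsto[v_\lambda\ot w]$ respects these filtrations. On graded pieces it sends $u\ot u'$, with $u$ of weight $\eta$, to $[v_\lambda\ot u]\ot[v_{\lambda+\eta}\ot u']$. So the associated graded lattice of $\Phi(VV')$ is $\bigoplus_\eta\Phi^\lambda(V)_\eta\ot\Phi^{\lambda+\eta}(V')$. By Lemma~\ref{l:key}, the inclusion is an equality.
\end{proof}

Rescale $F_i$, and $E_i$ inversely, so that $F_iv_{\omega_i}$ generates $\Phi(\V_{\omega_i})_{\omega_i-\alpha_i}$. This changes neither the coproduct nor the braiding. By exactness and Lemma~\ref{l:mon}, $\Phi(\V_\lambda)$ is the intersection of $(\V_\lambda)_L$ with a tensor product of lattices $\Phi(\V_{\omega_j})$. The coproduct formula for divided powers then gives
\begin{equation}\label{eq:div}
\Phi(\V_\lambda)_{\lambda-n\alpha_i}=S\,F_i^{(n)}v_\lambda.
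\end{equation}

\begin{Lemma}\label{l:stable}
The lattice $\Phi(V)$ is stable under all $F_i^{(n)}$ and $E_i^{(n)}$.
\end{Lemma}

\begin{proof}
Let $u\in\Phi(V)_\eta$, and let $\lambda$ be sufficiently dominant. The vector $F_i^{(n)}v_\lambda\ot u$ lies in $\Phi(\V_\lambda V)$. Modulo the images of the $F_j$, it is a unit times $v_\lambda\ot F_i^{(n)}u$. By \eqref{eq:Phi}, $F_i^{(n)}u\in\Phi(V)$.

For $E_i^{(n)}$ we use induction on $n$, for all $V$ at once. Choose $\lambda$ so that $\zeta=\lambda+\eta$ is special. Let $Y$ be the subquotient of $\V_\lambda V$ with layers $\zeta+r\alpha_i$, $0\le r\le n$. The layer at $\zeta$ splits off by Corollary~\ref{c:special}. By \eqref{eq:div}, $\Phi(Y)_\zeta$ is therefore spanned by highest weight vectors and by vectors $F_i^{(r)}y$, with $r\ge1$ and $y\in\Phi(Y)_{\zeta+r\alpha_i}$.

We have $E_i^{(s)}y=0$ for $s>n-r$. So the commutation formula shows that $E_i^{(n)}F_i^{(r)}y$ is a quantum binomial coefficient times $E_i^{(n-r)}y$. By induction it lies in $\Phi(Y)$. Thus $E_i^{(n)}\Phi(Y)_\zeta\subset\Phi(Y)$. The vector $v_\lambda\ot u$ lies in the submodule formed by the layers $\ge\zeta$, so it has an image in $\Phi(Y)_\zeta$. Applying $E_i^{(n)}$ shows that $[v_\lambda\ot E_i^{(n)}u]\in m_{\zeta+n\alpha_i}(\V_\lambda V)$, as required.
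\end{proof}

\subsection{Proof of Theorem~\ref{A}}
We now have an exact braided functor $\Phi$ from modules with flags in $\sK_S$ to $S$-free objects of $\sC_S$. Fix a special $\tau\in\Lambda^+$. Since $\VV_\tau$ is simple modulo $h$, we have $\Phi(\V_\tau)\cong\VV_\tau$, which is projective. So $\Phi$ takes
\[
Z_\zeta=\V_\tau\V_{-w_0\tau}\V_\zeta
\]
to a projective object, which has a Weyl flag. This flag and the image of the flag of $Z_\zeta$ are saturated filtrations with the same generic fibre, so they coincide. Since $\V_\zeta$ occurs in $Z_\zeta$, we get $\Phi(\V_\zeta)\cong\VV_\zeta$ for every $\zeta$. Note also that $\Phi(Z_\zeta)$ maps onto $\VV_\zeta$.

We show by induction on $\lambda$ that $\Phi$ extends to an equivalence between the truncations $\preceq\lambda$. Put $Z=\bigoplus_{\zeta\preceq\lambda}Z_\zeta$, $P=Z^{\preceq\lambda}$ and $P'=Z^{\prec\lambda}$. Then $\Phi P$ and $\Phi P'$ are projective generators of the corresponding truncations of $\sC_S$. By induction, $P'$ is projective in the truncation $\prec\lambda$. With $m=m_\lambda(Z)$, the functor $\Phi$ maps the first of the following exact sequences to the second:
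\begin{gather*}
0\to\Hom(P,\V_\lambda)\to m^*\to\Ext^1(P',\V_\lambda)\to\Ext^1(P,\V_\lambda)\to0,\\
0\to\Hom(\Phi P,\VV_\lambda)\to m^*\to\Ext^1(\Phi P',\VV_\lambda)\to0.
\end{gather*}
Hence $\Ext^1(P',\V_\lambda)\to\Ext^1(\Phi P',\VV_\lambda)$ is surjective.

A projective object of the truncation $\prec\lambda$ has projective dimension at most one in the truncation $\preceq\lambda$. So these two $\Ext^1$ groups have lengths $-\chi(P',\V_\lambda)$ and $-\chi(\Phi P',\VV_\lambda)$. The lengths are equal by Lemma~\ref{l:det}, and the surjection is bijective. It follows that $\Ext^1(P,\V_\lambda)=0$ and $\Hom(P,\V_\lambda)=\Hom(\Phi P,\VV_\lambda)$.

For $\mu\prec\lambda$ we have $\RHom(P,\V_\mu)=\RHom(P',\V_\mu)$. So $P$ is projective, and $\Phi$ is bijective on $\Hom(P,V)$ for every $V$ with a flag in the truncation. In particular $\End P=\End\Phi P$. Counting indecomposable summands shows that $P$ is a generator, which completes the induction.

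The resulting equivalence $\sK_S\simeq\sC_S$ is braided on all objects, by right exactness. Restricting it to the objects killed by $h$ proves the theorem. \qed

\medskip
From now on we identify $\sK$ with $\sC$ through $\KL$. This category is rigid, so $-\bt V$ is exact on $\sO_S$ and $\tilde\sO$, with adjoint $-\bt V^*$.

\section{Wakimoto modules}\label{s:wak}

\subsection{Twisting functors}
For a simple affine root $\alpha_i$, let $T_iN$ be the cone of $N\to N[f_i^{-1}]$, twisted by a lift of $s_i$. This is Arkhipov's twisting functor; geometrically it is convolution with $j_{s_i,*}$. We use the following standard facts \cite{Ark,Ara,FG}.
\begin{itemize}
\item The $T_i$ are autoequivalences of $D^b(\tilde\sO)$ satisfying the braid relations, and $T_i^{-1}N=(T_iN^\vee)^\vee$.
\item For $w$ in the affine Weyl group, $T_w\M_\lambda$ is a module with the character of $\M_{w\cdot\lambda}$.
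\item If $(\hat\lambda+\hat\rho,\alpha_i)\ge0$, then $T_i\M_\lambda\cong\M_{s_i\cdot\lambda}$.
\end{itemize}

The affine Weyl group contains the translations $t_\gamma:\lambda\mapsto\lambda+\gamma$, for $\gamma$ in $k$ times the coroot lattice. Below, $\gamma$ always denotes such an element lying in $\Lambda^+$. The functors $J_\gamma=T_{t_{-\gamma}}$ preserve $D^b(\sO)$, and $J_\gamma J_{\gamma'}=J_{\gamma+\gamma'}$.

Write $\lambda=w\cdot\lambda_0$, with $(\hat\lambda_0+\hat\rho,\alpha_i)\le0$ for all $i$. Then $\M_{\lambda_0}$ is simple, $T_{w^{-1}}\M_\lambda=\M_{\lambda_0}$, and $T_w\M_{\lambda_0}=\M_\lambda^\vee$. Suppose that $\lambda$ is dominant. Counting walls gives $\ell(t_\gamma w)=\ell(t_\gamma)+\ell(w)$. It also gives $\ell(t_{-\gamma}w)+\ell(w)=\ell(t_\gamma)$ when $\lambda-\gamma+\rho$ is strictly antidominant. Hence $J_\gamma\M_{\lambda+\gamma}=\M_\lambda$, and in the second case $J_\gamma\M_\lambda=\M_{\lambda-\gamma}^\vee$.

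As in \cite[\S4.4]{Liu}, define the Wakimoto module $\W_\xi=J_\gamma\M_{\xi+\gamma}$, for any $\gamma$ with $\xi+\gamma$ dominant. Thus $J_\gamma\W_\xi=\W_{\xi-\gamma}$. We have $\W_\xi=\M_\xi$ if $\xi$ is dominant, and $\W_\xi=\M_\xi^\vee$ if $\xi+\rho$ is strictly antidominant.

\begin{Lemma}\label{l:van}
Let $f$ be a locally $\mathrm{ad}$-nilpotent element of a Lie algebra $\fa$, acting invertibly on a module $Z$. Then $H_\bullet(\fa,Z)=0$. The same holds for homology relative to a torus acting semisimply.
\end{Lemma}

\begin{proof}
The action of $f$ on the Chevalley complex is both invertible and null-homotopic. In the relative case, the lowest nonzero group would survive in the spectral sequence converging to absolute homology.
\end{proof}

\subsection{Relation to semi-infinite cohomology}
The next proposition is known; see \cite{Ark,FG,Ga}. We include the argument to fix the normalizations.

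\begin{Proposition}\label{p:wak}
The modules $\W_\xi$ generate $D^b(\sO)$. We have $\RHom(\W_\xi,\W_\xi)=\C$, and $\RHom(\W_\mu,\W_\xi)=0$ unless $\mu\le\xi$. Moreover,
\[
\si(\n^-(\K),\W_\xi)^\mu=\delta_{\mu,\xi+2\rho}\,\C[-d],\qquad\si(\n(\K),\W^\vee_\xi)^\mu=\delta_{\mu,\xi}\,\C.
\]
\end{Proposition}

\begin{proof}
The statement about $\RHom$ follows from \eqref{eq:order}. For $\fa=w\hat\n^-$, consider
\[
C_w(N)=\mathrm C_\bullet(\fa,N)\ot\det(\fa\cap\hat\n)^{-1}[-\ell(w)]=N\ot{\textstyle\bigwedge}(\fa\cap\hat\n^-)\ot{\textstyle\bigwedge}(\fa\cap\hat\n)^*.
\]
If $s_iw>w$, then $f_i\in\fa$. So Lemma~\ref{l:van} and induction give $C_w(T_wN)_{w\cdot\hat\eta}\simeq C_1(N)_{\hat\eta}$. The latter complex is dual to $\RHom(N,\M_\eta^\vee)$.

The $L_0$-degrees in $C_w(N)$ are bounded below independently of $w$. So only finitely many weights $\hat\eta$ with $\eta\in\Lambda$ occur in these complexes. Take $w=t_{-\gamma}$ with $\gamma$ large. Then $J_\gamma^{-1}N$ is built from Verma modules $\M_{\eta+\gamma}$ with dominant highest weights. This proves generation.

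In a fixed $L_0$-degree and for large $\gamma$, the complex $C_{t_{-\gamma}}(N)$ is the semi-infinite complex of $\n^-(\K)\oplus t^{-1}\ft[t^{-1}]$ with respect to $t\n^-(\cO)$. The second summand extracts the multiplicities of Fock modules. For $N=\W_\xi$ we obtain $\C$, in degree $0$ and weight $\xi$. Passing to the lattice $\n^-(\cO)$ tensors this by $\C_{2\rho}[-d]$. The last formula follows in the same way with $w=t_\gamma$, since $T_{t_\gamma}^{-1}\W_\xi^\vee=\M_{\xi-\gamma}$ for large $\gamma$.
\end{proof}

\subsection{Relation to fusion}

\begin{Proposition}\label{p:comm}
If $V\in\sK$ has a flag, then $T_i(X\bt V)\cong(T_iX)\bt V$ for all $X\in D^b(\tilde\sO)$.
\end{Proposition}

\begin{proof}
Put $C(X,Y')=\mathrm C_\bullet(\g_{\rm out},\ft;X\ot V\ot Y')$. Resolving $X$ by flags and $Y$ by coflags, Lemma~\ref{l:blocks} gives $\RHom(X\bt V,Y)=C(X,Y')^*$. Let $X_1$ be the cone of $X\to X[f_i^{-1}]$, and define $Y_1$ likewise.

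The element $f_i\in\g_{\rm out}$ acts locally nilpotently on $V$, on $Y'$, and on the cohomology of $X_1$. So Lemma~\ref{l:van} shows that $C(X[f_i^{-1}],Y')$ and $C(X_1,Y[f_i^{-1}]')$ are acyclic. Hence
\[
C(X,Y')\simeq C(X_1,Y')[-1]\simeq C(X_1,Y_1').
\]
A lift of $s_i$ to $G[t^{\pm1}]$ normalizes $\g_{\rm out}$ and $\ft$. It is regular at $1$, so it acts on $V$. Twisting by it gives $\RHom(X\bt V,Y)\cong\RHom(T_iX\bt V,T_iY)$, naturally in $Y$. Since $T_i$ is an equivalence, the Yoneda lemma applies.
\end{proof}

\begin{Corollary}\label{c:wak}
Let $\nu,\lambda\in\Lambda^+$ and $\xi\in\Lambda$.
\begin{enumerate}
\item The module $\M_\nu\bt\V_\lambda$ is filtered by the $\W_\eta$, with multiplicities $\dim(V_\lambda)_{\eta-\nu}$.
\item If $\nu$ is sufficiently dominant, depending only on $\xi$, then $\RHom(\M_\nu\bt\V_\lambda,\W_\xi)$ lies in degree $0$ and has dimension $\dim(V_\lambda)_{\xi-\nu}$.
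\end{enumerate}
\end{Corollary}

\begin{proof}
For large $\gamma$, all highest weights in the flag of $\M_{\nu+\gamma}\bt\V_\lambda$ are dominant. Applying $J_\gamma$ gives (1). For (2), choose $\gamma$ with $\W_{\xi-\gamma}=\M^\vee_{\xi-\gamma}$, and let $\nu-\gamma$ be dominant. Then $J_\gamma$ identifies the complex with $\RHom(\M_{\nu-\gamma}\bt\V_\lambda,\M_{\xi-\gamma}^\vee)$.
\end{proof}

Since $\W_\xi$ has no higher self-extensions, it lifts uniquely to an $S$-free object of $\sO_S$. The lift has the same generic fibre as $\M_\xi$. The statements about $\RHom$ above lift to $S$ by Nakayama's lemma. So does the filtration in Corollary~\ref{c:wak}: lift the embedding of a layer with maximal $\eta$, and pass to the cokernel.

\begin{Lemma}\label{l:chiW}
In $\sO_S$ we have $\chi(\W_\eta,\W_\xi)=-n(\eta,\xi)-n(\xi,\eta)$ for $\eta<\xi$.
\end{Lemma}

\begin{proof}
If $Z$ is killed by $h$ and $Y$ is $S$-free, then
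\[
\RHom(Y,Z)=\RHom_\sO(Y/h,Z),\qquad\RHom(Z,Y)=\RHom_\sO(Z,Y/h)[-1].
\]
The Euler form of $\sO$ is symmetric, because the classes of Verma modules are orthonormal. Hence $\chi(Y,Z)+\chi(Z,Y)=0$. It follows that $\chi(X,Y)+\chi(Y,X)$ depends only on the generic fibres of the $S$-free objects $X$ and $Y$. Replace Wakimoto modules by Verma modules, and use Lemma~\ref{l:det} and $\chi(\W_\xi,\W_\eta)=0$.
\end{proof}

\section{The extension to Iwahori-equivariant modules}\label{s:ext}

\subsection{The positive half}
In this section $v_\lambda$ is a highest weight vector of $\VV_\lambda\in\sC$. Let $b_{\lambda,\mu}:\VV_{\lambda+\mu}\to\VV_\lambda\ot\VV_\mu$ send $v_{\lambda+\mu}$ to $v_\lambda\ot v_\mu$. We normalize the maps \eqref{eq:phi} in $\sO_S$ so that $\phi_{0,0}=1$ and
\begin{equation}\label{eq:coass}
(\phi_{\nu,\lambda}\bt1)\phi_{\nu+\lambda,\mu}=(1\bt b_{\lambda,\mu})\phi_{\nu,\lambda+\mu}.
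\end{equation}
The two sides are injective modulo $h$, so they differ by a unit. Choose the $\phi_{0,\lambda}$, and define $\phi_{\lambda,\mu}$ by the case $\nu=0$. The general case follows by composing with the injection $\phi_{0,\nu}\bt1\bt1$.

Let $\sP$ be the category of modules $\C_\nu\ot V\in\sB$, indexed by pairs $\nu\in\Lambda^+$, $V\in\sC$. By rigidity and the universal property of Weyl modules,
\[
\Hom_\sB(\C_{\nu+\lambda}\ot V,\C_\nu\ot V')=\Hom_\sC(\VV_\lambda\ot V,V'),
\]
and the left side vanishes unless $\lambda$ is dominant. Send $\C_\nu\ot V$ to $\M_\nu\bt V$, and the morphism given by $g$ to $(1\bt g)(\phi_{\nu,\lambda}\bt1)$. By \eqref{eq:coass}, this is a $\sC$-module functor $\Psi:\sP\to\sO_S$.

For $\mu\in\Lambda$ and sufficiently dominant $\lambda$, put $P_\mu^\lambda=\C_{\mu+\lambda}\ot\VV_{-w_0\lambda}$. This $U^+$-module is generated by its lowest weight vector, of weight $\mu$. It is free in a range of degrees that grows with $\lambda$. So the $P_\mu^\lambda$ form an inverse system, and
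\begin{equation}\label{eq:dense}
X_\mu=\colim_\lambda\Hom(P_\mu^\lambda,X)\qquad(X\in\sB).
\end{equation}
For $N\in\sO_S$, define a locally nilpotent $U^+$-module as the coend
\[
F^0(N)=\int^{X\in\sP}\Hom(\Psi X,N)\ot X.
\]
By \eqref{eq:dense}, $F^0(N)_\mu=\colim_\lambda\Hom(\Psi P_\mu^\lambda,N)$. The maps $f\mapsto f\bt1$ make $F^0$ a lax $\sC$-module functor. Since $\sC$ is rigid, the structure maps $F^0(N)\ot V\to F^0(N\bt V)$ are isomorphisms.

\subsection{The negative half}
Put $Y=F^0(N)$. The automorphism $e_{N,V}$ induces a $U^+$-linear automorphism $e_{Y,V}$ of $Y\ot V$. For $V\in\sC$, set $\sigma_V=c_{V,Y}^{-1}e_{Y,V}$.

\begin{Lemma}\label{l:half}
The maps $\sigma_V$ extend uniquely to a structure of an object of $\sQ_S$ on $Y$. This makes $F^0:\sO_S\to\sQ_S$ a $\sC$-module functor.
\end{Lemma}

\begin{proof}
Equation \eqref{eq:braid} says that
\begin{equation}\label{eq:sigma}
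\sigma^{Y\ot V}_{V'}=(\sigma^Y_{V'}\ot1)(1\ot c_{V,V'}).
\end{equation}
Together with the definition of $e$ through $\theta$, it also gives $e_{Y,V\ot V'}=c_{V,V'}^{-1}e_{Y,V'}c_{V,V'}e_{Y,V}$. Naturality of $c_{V,-}$ with respect to $e_{Y,V'}$ turns this into $c_{V,Y}e_{Y,V'}c_{V,Y}^{-1}e_{Y,V}$. Hence $\sigma_{V\ot V'}=\sigma_{V'}\sigma_V$.

Next we show that
\begin{equation}\label{eq:top}
\sigma_{\VV_\lambda}(y\ot v_\lambda)=q^{(\mu+2h\rho,\lambda)}\,v_\lambda\ot y\qquad(y\in Y_\mu).
\end{equation}
Let $y_\nu\in F^0(\M_\nu)_\nu$ be the highest weight vector given by the identity of $\Psi\C_\nu$. By naturality in $N$, we may take $N=\M_\nu\bt V$ and $y=y_\nu\ot u$. By \eqref{eq:sigma} and \eqref{eq:R}, we may then take $N=\M_\nu$ and $y=y_\nu$. The vector $y_\nu\ot v_\lambda$ is the image of $y_{\nu+\lambda}$ under $\phi_{\nu,\lambda}$. So $e$ multiplies it by the ratio of twists, which is $q^{2(\nu+h\rho,\lambda)}$. Now \eqref{eq:R} gives \eqref{eq:top}.

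Define $\sigma_{\C_\nu}$ by the formula in Section~\ref{ss:quantum}, and extend $\sigma$ multiplicatively to $\sP$. Every morphism in $\sP$ is composed of an inclusion $\C_\lambda\to\VV_\lambda$ and a morphism in $\sC$. So $\sigma$ is natural on $\sP$, by \eqref{eq:top}. By \eqref{eq:dense}, each $X\in\sB$ equals $\int^{P\in\sP}\Hom(P,X)\ot P$. Thus $\sigma$ extends uniquely to $\sB$. The identity $\sigma_{X\ot X'}=\sigma_{X'}\sigma_X$ holds for $X'\in\sC$ by construction. It then holds for the submodules $\C_\nu\ot V\subset\VV_\nu\ot V$, and for quotients of their sums, which exhaust $\sB$. The last assertion is \eqref{eq:sigma}.
\end{proof}

Let $F$ be the right derived functor of $F^0:\sO\to\sQ$, formed with injective ind-objects. Its cohomology is
\[
H^i(F(N))_\mu=\colim_\lambda\Ext^i_\sO(\Psi P_\mu^\lambda/h,N).
\]
The functor $-\bt V$ has an exact left adjoint, so it preserves injectives. This proves property (3) of Theorem~\ref{B}. The next lemma contains property (1).

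\begin{Lemma}\label{l:res}
For $N\in\sK$, the object $F(N)$ is the quantum group module $N$, placed in degree $0$. The functor $\Psi$ preserves surjections.
\end{Lemma}

\begin{proof}
By \eqref{eq:coass}, the surjections $\M_\nu\to\M_0\bt\V_\nu\to\V_\nu$ intertwine $\phi$ and $b$. They give isomorphisms, natural on $\sP$,
\begin{equation}\label{eq:res}
\Hom(\M_\nu\bt V,N)=\Hom_\sC(\VV_\nu,N\ot V^*)=\Hom_\sB(\C_\nu\ot V,N).
\end{equation}
Hence $F^0(N)=N$, compatibly with the action of $\sC$. Also $\sigma_V=c_{N,V}$, since $e_{N,V}$ is the double braiding. In particular $F^0$ is exact on $\sK$. By \eqref{eq:ext} and adjunction, $\Ext^i_\sO(\M_\nu\bt V,N)=\Ext^i_\sK(\V_\nu\bt V,N)$. So modules with coflags in $\sK$ are $F^0$-acyclic. Every $N\in\sK$ has a finite resolution by such modules, which proves the first claim.

Let $X\to\C_\nu\ot V$ be a surjection in $\sP$. For large $\lambda$, the projection $P_\nu^\lambda\ot V\to\C_\nu\ot V$ lifts to $X$, by \eqref{eq:dense} applied to $X\ot V^*$. So it suffices to show that $\Psi P_\nu^\lambda\to\M_\nu$ is surjective. The simple quotient of $\M_\nu$ lies in $\sK$, and the composite map to it is nonzero by \eqref{eq:res}.
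\end{proof}

\subsection{Proof of Theorem~\ref{B}}
We work over $S$. By Corollary~\ref{c:wak}, for large $\lambda$ the complex $\RHom(\Psi P_\mu^\lambda,\W_\xi)$ is a free module of rank $p(\xi-\mu)$ in degree $0$. The transition maps are injective modulo $h$ by Lemma~\ref{l:res}, hence bijective. So $F^0$ is exact on modules filtered by Wakimoto modules, and on them it reduces modulo $h$ to $F$. The module $F^0(\W_\xi)$ is $S$-free and has the character of $\MM_\xi$. A generator of its top weight space gives a map
\begin{equation}\label{eq:unit}
\MM_\xi\to F^0(\W_\xi).
\end{equation}
It is injective, since the determinants in Lemma~\ref{l:shap} are nonzero.

\smallskip\noindent\emph{Step 1: a quasi-hereditary algebra.}
Fix an interval $\Sigma=\{\eta:\mu_0\le\eta\le\xi_0\}$, and take $\lambda$ large. For $\mu\in\Sigma$, let $Q_\mu$ be the quotient of $\Psi P_\mu^\lambda$ by its layers $\W_\eta$ with $\eta\not\le\xi_0$. It is filtered by the $\W_\eta$ with $\eta\in\Sigma$, with multiplicities $p(\eta-\mu)$. For every $N$ filtered by these modules,
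\begin{equation}\label{eq:Q}
\RHom(Q_\mu,N)=F^0(N)_\mu.
\end{equation}
Put $Q=\bigoplus_{\mu\in\Sigma}Q_\mu$ and $\sA=\End(Q)^{\rm op}$. By descending induction, each $\W_\eta$ with $\eta\in\Sigma$ lies in the triangulated category generated by the $Q_\mu$. So $\RHom(Q,-)$ is fully faithful on these objects. Hence $\sA$ is split quasi-hereditary over $S$, with standard modules
\[
\Delta(\xi)=\Hom(Q,\W_\xi)=\bigoplus_{\mu\in\Sigma}F^0(\W_\xi)_\mu.
\]
Let $\nabla(\xi)$ be the costandard modules \cite[Proposition 4.19]{Ro}. They are $S$-free, and $\RHom(\Delta(\eta),\nabla(\xi))=\delta_{\eta,\xi}S$. Since $\sA$ is generically semisimple, $\Delta(\xi)\subset\nabla(\xi)$ are lattices in one space, and they agree in weight $\xi$.

\smallskip\noindent\emph{Step 2: comparison of lattices.}
By \eqref{eq:Q} and the Yoneda lemma, $U^+$ acts between the weights in $\Sigma$ through elements of $\sA$. Thus $U^+_{\xi-\mu}$ maps $\nabla(\xi)_\mu$ into $\nabla(\xi)_\xi=S$. We obtain inclusions of lattices
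\begin{equation}\label{eq:chain}
(\MM_\xi)_\mu\subset\Delta(\xi)_\mu\subset\nabla(\xi)_\mu\subset\Hom(U^+_{\xi-\mu},S).
\end{equation}
The filtration of $Q_\mu$ and Lemma~\ref{l:chiW} show that the middle inclusion has colength
\[
\sum_{\eta\in\Sigma}p(\eta-\mu)\,\chi\bigl(\Delta(\eta),\nabla(\xi)/\Delta(\xi)\bigr)=\sum_{\eta<\xi}p(\eta-\mu)\bigl(n(\eta,\xi)+n(\xi,\eta)\bigr).
\]
By Lemma~\ref{l:shap}, this is the colength of the whole chain. So the first and third inclusions in \eqref{eq:chain} are equalities. As $\Sigma$ is arbitrary, \eqref{eq:unit} is an isomorphism. This proves property (2).

\smallskip\noindent\emph{Step 3: full faithfulness.}
Let $\Pi_\mu$ be induced from the quotient of $U^+\ot\C_\mu$ by its weights $\not\le\xi_0$. The identity of $Q_\mu$ is a vector in $F^0(Q_\mu)_\mu$, and gives a map $\Pi_\mu\to F^0(Q_\mu)$. Both modules are filtered by Verma modules. The multiplicity modules of $\MM_\eta$ are $S\ot U^+_{\eta-\mu}$ and
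\[
\Hom_\sA\bigl(\Hom(Q,Q_\mu),\nabla(\eta)\bigr)^*=(\nabla(\eta)_\mu)^*.
\]
The induced map between them is the transpose of the third inclusion in \eqref{eq:chain}. Hence $\Pi_\mu\cong F^0(Q_\mu)$.

Now set $h=0$. A module $Y\in\sQ$ with weights $\le\xi_0$ has an injective resolution over $U^+$ with weights $\le\xi_0$. So $\RHom_\sQ(\Pi_\mu,Y)=Y_\mu$. Comparing with \eqref{eq:Q}, we see that $F$ is fully faithful on the category generated by the $Q_\mu$. That category contains $\W_\eta$ for all $\eta\in\Sigma$. Thus
\[
\RHom(\W_\mu,\W_\xi)\cong\RHom(\MM_\mu,\MM_\xi)
\]
whenever $\mu\le\xi$, and both sides vanish otherwise. By Proposition~\ref{p:wak}, $F$ is an equivalence $D^b(\sO)\to\sQ^c$. Passing to ind-completions finishes the proof. \qed

\section{Comparison of the cohomology functors}\label{s:coh}

We prove Theorem~\ref{C}. All functors in it are continuous, so it suffices to treat compact objects.

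\begin{Lemma}\label{l:unique}
Let a small DG category be generated by objects $E_\eta$, indexed by a partially ordered set. Suppose that $\RHom(E_\eta,E_\eta)=\C$, and that $\RHom(E_\eta,E_{\eta'})=0$ unless $\eta\le\eta'$. Then, up to isomorphism, there is at most one DG functor to complexes, of a given variance, with values $\delta_{\eta,\xi}\C$ on the $E_\eta$.
\end{Lemma}

\begin{proof}
Passing to the opposite category if necessary, assume that the functor is contravariant. It is represented by an ind-object $Z$. Let $Z_0$ be the projection of $E_\xi$ to the right orthogonal of the $E_\eta$ with $\eta<\xi$. A nonzero map $E_\xi\to Z$ factors through $Z_0$. The map $Z_0\to Z$ induces an isomorphism on every $\RHom(E_\eta,-)$, so it is an isomorphism.
\end{proof}

\subsection{Negative level}
By Proposition~\ref{p:wak}, Theorem~\ref{B} and \eqref{eq:gor}, both sides of Theorem~\ref{C}(2) take $\W_\xi$ to $\delta_{\mu,\xi+2\rho}\C[-d]$. So (2) follows from Lemma~\ref{l:unique}.

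Let $M$ be $G(\cO)$-equivariant. A lift of $w_0$ to $G$ identifies $\si(\n(\K),M)^\mu$ with $\si(\n^-(\K),M)^{w_0\mu}$. On $\KL(M)$ we use Lusztig's symmetry attached to $w_0$ \cite{Lu1}. It exchanges the actions of the two halves, up to a diagram automorphism, signs and factors $K_i$. These can be absorbed by rescaling weight spaces, and they preserve the divided power forms and their duals. So the symmetry identifies $\Co(\UK(\n),\KL(M))^\mu$ with $\Co(\UK(\n^-),\KL(M))^{w_0\mu}$. Now (3) follows from (2) and Theorem~\ref{B}(1).

\subsection{Duality}
We use the following facts about the Arkhipov--Gaitsgory pairing between the levels $\kappa'$ and $\kappa$; see \cite[\S2.2, Lemma 3.2, Proposition 4.7]{Liu} and \cite{Ga}. The pairing defines an anti-equivalence $\D_I$ on compact objects, with $\langle N',\D_IN\rangle_I=\RHom(N,N')$. This anti-equivalence is compatible with its $G(\cO)$-equivariant version. The transpose of $j_{\check\lambda,*}\star-$ is $j_{-\check\lambda,*}\star-$. Finally,
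\begin{equation}\label{eq:pair}
\si(\n(\K),M)^\mu\cong\langle\W_{-\mu-2\rho}[d],M\rangle_I\qquad(M\in\hat\g_\kappa\md^I).
\end{equation}

The quantum counterpart is due to Gaitsgory \cite[\S8]{Ga}. We give a proof valid for every $q$.

\begin{Lemma}\label{l:dual}
There is an anti-equivalence $\D^q$ of $\sQ^c$ that extends $V\mapsto V^*$ on $\sC$ and takes $\MM_\xi$ to $\MM_{-\xi-2\rho}[d]$.
\end{Lemma}

\begin{proof}
The indecomposable injective locally nilpotent $U^+$-modules are the restrictions $I_\mu$ of $\mathrm{coInd}\,\C_\mu$. The projection formulas give $\Ind I_\mu=\mathrm{coInd}(\MM_0\ot\C_\mu)$. By \eqref{eq:gor}, $\RHom_\sQ(\C,\Ind I_\mu)=\delta_{\mu,-2\rho}\C[-d]$. Taking injective resolutions, we get
\[
\RHom_\sQ(\C,\Ind X)=\RHom_{U^+}(\C_{-2\rho},X)[-d].
\]
For $X=\C_\xi\ot Y$ this reads $\RHom(\C,\MM_\xi\ot Y)=\RHom(\MM_{-\xi-2\rho}[d],Y)$. So the formula $\RHom(\D^qY',Y)=\RHom(\C,Y'\ot Y)$ defines a functor $\D^q$ on $\sQ^c$ with the stated values. The braiding gives a natural map $\D^q\D^qY\to Y$. For $Y=\MM_\xi$ it is a nonzero endomorphism, hence an isomorphism. It is therefore always an isomorphism.
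\end{proof}

Define $F^\kappa=\D^q\circ F\circ\D_I^{-1}$ on compact objects, and extend it by continuity. It is an equivalence. By Theorem~\ref{B}(1), it extends Liu's functor $\KL^\kappa=\D^q\circ\KL\circ\D_{G(\cO)}^{-1}$.

\subsection{Positive level}
Put $\xi=-\mu-2\rho$, and let $M=\D_IN$. By \eqref{eq:pair}, Theorem~\ref{B} and Lemma~\ref{l:dual},
\[
\si(\n(\K),M)^\mu=\RHom(N,\W_\xi[d])=\RHom(F(N),\MM_\xi[d])=\RHom(\MM_\mu,F^\kappa(M)).
\]
The last complex is $\Co(\UL(\n),F^\kappa(M))^\mu$. This proves (1).

For (4), transpose the convolutions in the definition of $\si_!$, and pass to the cofinal set of translations $\gamma$. This gives
\[
\si_!(\n(\K),M)^\mu=\colim_\gamma\RHom(N,Z_\gamma)[d],\qquad Z_\gamma=T_{t_\gamma}J_\gamma\W_\xi.
\]
For $N=\W_\eta^\vee$ and large $\gamma$,
\[
\RHom(\W_\eta^\vee,Z_\gamma)=\RHom(\M_{\eta-\gamma},\M_{\xi-\gamma}^\vee)=\delta_{\eta,\xi}\,\C.
\]

We check that for $\eta=\xi$ the transition map from $\gamma$ to $\gamma+\gamma'$ is an isomorphism. It is obtained by applying $\RHom(\M_{\xi-\gamma-\gamma'},-\star\M^\vee_{\xi-\gamma})$ to $j_{w,!}\to j_{w,*}$, where $w=t_{-\gamma'}$. The cone of the latter map is built from the $j_{y,!}$ with $\ell(y)<\ell(w)$. The module $j_{y,!}\star\M^\vee_{\xi-\gamma}$ has the character of $\M_{y\cdot(\xi-\gamma)}$. Since $\xi-\gamma+\rho$ is strictly antidominant, $w$ raises the Bruhat length of $\xi-\gamma$ by exactly $\ell(w)$, while $y$ raises it by less. So $\RHom(\M_{\xi-\gamma-\gamma'},-)$ vanishes on these modules, as required.

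Apply Lemma~\ref{l:unique} to the objects $\W_\eta^\vee$. By Proposition~\ref{p:wak}, we obtain
\[
\colim_\gamma\RHom(N,Z_\gamma)\cong\bigl(\si(\n(\K),N)^\xi\bigr)^*,
\]
naturally in $N\in D^b(\sO)$. If $N$ is $G(\cO)$-equivariant, part (3) and \eqref{eq:PD} now give
\[
\si_!(\n(\K),M)^\mu\cong\bigl(\Co(\UK(\n),\KL(N))^{-\mu-2\rho}\bigr)^*[d]\cong\Co(\UK(\n),\KL^\kappa(M))^\mu[2d].
\]
This completes the proof of Theorem~\ref{C}. \qed

\medskip
The shift in (4) cannot be omitted. For the vacuum module and $\mu=0$, the quantum cohomology is $\C$, so the left side is $\C[2d]$.

\begin{thebibliography}{BBJ}
\bibitem[AK]{AK} H.~H. Andersen and U. Kulkarni, \emph{Sum formulas for reductive algebraic groups}, Adv. Math. 217 (2008), 419--447.
\bibitem[Ara]{Ara} T. Arakawa, \emph{Two-sided BGG resolutions of admissible representations}, Represent. Theory 18 (2014), 183--222.
\bibitem[Ark]{Ark} S. Arkhipov, \emph{A new construction of the semi-infinite BGG resolution}, preprint, 1996.
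\bibitem[BBJ]{BBJ} D. Ben-Zvi, A. Brochier and D.~Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. 24 (2018), 4711--4748.
\bibitem[CF]{CF} L. Chen and Y. Fu, \emph{An extension of the Kazhdan--Lusztig equivalence}, arXiv:2111.14606.
\bibitem[DK]{DK} C. De Concini and V.~G. Kac, \emph{Representations of quantum groups at roots of $1$}, Progr. Math. 92, Birkh\"auser, 1990, 471--506.
\bibitem[Dr]{Dr} V.~G. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990), 1419--1457.
\bibitem[EP]{EP} P. Etingof and D. Penneys, \emph{Rigidity of non-negligible objects of moderate growth in braided categories}, arXiv:2412.17681.
\bibitem[Fi]{Fi} P. Fiebig, \emph{Centers and translation functors for the category $\cO$ over Kac--Moody algebras}, Math. Z. 243 (2003), 689--717.
\bibitem[FG]{FG} E. Frenkel and D. Gaitsgory, \emph{Local geometric Langlands correspondence and affine Kac--Moody algebras}, Progr. Math. 253, Birkh\"auser, 2006, 69--260.
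\bibitem[Ga]{Ga} D. Gaitsgory, \emph{A conjectural extension of the Kazhdan--Lusztig equivalence}, Publ. Res. Inst. Math. Sci. 57 (2021), 1227--1376.
\bibitem[KK]{KK} V.~G. Kac and D.~A. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979), 97--108.
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Tensor structures arising from affine Lie algebras, I--IV}, J. Amer. Math. Soc. 6 (1993), 905--1011; 7 (1994), 335--453.
\bibitem[Liu]{Liu} C.-C. Liu, \emph{Semi-infinite cohomology and Kazhdan--Lusztig equivalence at positive level}, arXiv:1807.01773.
\bibitem[LW]{LW} J. Liu and X. Wang, \emph{Knizhnik--Zamolodchikov connection and a Kazhdan--Lusztig correspondence at admissible levels}, arXiv:2612.08440.
\bibitem[Lo]{Lo} I. Losev, \emph{Quantum category $\cO$ vs affine Hecke category}, arXiv:2310.03153.
\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.
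\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Monodromic systems on affine flag manifolds}, Proc. Roy. Soc. London Ser. A 445 (1994), 231--246.
\bibitem[Mc]{Mc} R. McRae, \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.
\bibitem[Ro]{Ro} R. Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008), 119--158.
\bibitem[Si]{Si} Q. Situ, \emph{Category $\cO$ for hybrid quantum groups and non-commutative Springer resolutions}, arXiv:2308.07028.
\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Cyclotomic double affine Hecke algebras and affine parabolic category $\cO$}, Adv. Math. 225 (2010), 1523--1588.
\bibitem[Ya]{Ya} M. Yakimov, \emph{Categories of modules over an affine Kac--Moody algebra and finiteness of the Kazhdan--Lusztig tensor product}, J. Algebra 319 (2008), 3175--3196.
\end{thebibliography}

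\end{document}
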